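\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}

\title[The sphere, the paraboloid and sparse weights]{The sphere is better than the paraboloid for general sparse weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In $\R^d$, $d\ge 4$, we prove that a weighted $L^2$ restriction estimate which is sharp for the paraboloid improves by a power for the sphere, for all weights of positive codimension. No arithmetic structure is assumed. For $d\ge5$ and $d/2<\alpha<d$ we deduce an improvement of the Du--Zhang bound for spherical averages of Fourier transforms of $\alpha$-dimensional measures. In particular, the spherical and parabolic decay rates are different for every $\alpha\in[d-1,d)$. The proof uses refined decoupling, a discretized projection theorem, and a fourth order nondegeneracy of the Euclidean distance.
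\end{abstract}

\tableofcontents

\section{Introduction}

Let $S\subset\R^d$ be the unit sphere $S^{d-1}$ or the truncated paraboloid $P^{d-1}$, and let $X\subset B_R$ be a $1$-separated set. \emph{Weighted restriction theory} studies
$$C_S(X)=\|E_S\|_{L^2(S)\to l^2(X)},\qquad E_Sf(x)=\int_S f(\xi)e^{2\pi i x\cdot\xi}\,\dd\sigma(\xi).$$
The usual tools use only positive curvature, so they give the same bounds for both surfaces.

Iosevich and Zhang \cite{IZ} showed that the two constants can nevertheless be very different. Let
$$X_d=(R^{\beta}\Z^{d-1}\times R^{2\beta}\Z)\cap[-R,R]^d,\qquad 0<\beta<\tfrac12 .$$
An example from \cite{BBCRV} gives $C_{P^{d-1}}(X_d)^2\gtrsim R^{1-2\beta}$, while they proved $C_{S^{d-1}}(X_d)^2\lesssim_\e R^{1-3\beta+\e}$ for small $\beta$. They conjectured, in the case of the circle, that such a gain is typical of sparse weights. Their argument rests on Poisson summation and does not apply to sets without lattice structure.

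We prove a form of this conjecture in dimensions four and higher. The gains that we obtain are small and not explicit, and the cases $d=2,3$ remain open.

\subsection{Main results}
Let $n(X)$ be the largest number of points of $X$ in a tube of radius $R^{1/2}$ and length $R$. Carbery, Iliopoulou and Wang \cite{CIW} proved for both surfaces that
\begin{equation}\label{ciw}
C_S(X)^2\lesssim_\e R^\e\, n(X)^{\frac{2}{d+1}} .
\end{equation}
For the sphere, \eqref{ciw} is essentially an equality when $X$ is a point or all of $\Z^d\cap B_R$. Our main theorem says that it is never sharp for a sparse set, unless the right hand side is essentially $1$.

\begin{theorem}\label{main}
Let $d\ge4$ and $\kappa,\e>0$. There is $c>0$ such that, if $|X\cap B_t|\le R^c t^{d-\kappa}$ for all balls $B_t$ with $1\le t\le R^{1/2}$, then
$$C_{S^{d-1}}(X)^2\lesssim R^\e+R^{-c}\,n(X)^{\frac2{d+1}} .$$
\end{theorem}

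This is false for the paraboloid. Indeed, when $\beta\le\frac14$ the set $X_d$ satisfies the hypothesis for some $\kappa>0$, and $n(X_d)^{2/(d+1)}\sim R^{1-2\beta}$. The proof also separates the two surfaces for all $\beta<\frac12$, and for all sets that are no denser than $X_d$.

\begin{theorem}\label{growth}
Let $d\ge4$. There is $c=c(d)>0$ such that, if $0<\beta<\frac12$ and $|X\cap B_t|\lesssim(1+tR^{-\beta})^{d-1}(1+tR^{-2\beta})$ for all balls, then
$$C_{S^{d-1}}(X)^2\lesssim_\e R^\e\,(1+R^{1-2\beta-c\beta}).$$
\end{theorem}

We next turn to fractal weights. Let $\beta_d(\alpha,S)$ be the supremum of those $b$ for which
$$\int_S|\hat\mu(R\xi)|^2\,\dd\sigma(\xi)\lesssim R^{-b}$$
holds for all probability measures $\mu$ on the unit ball with $\mu(B_t)\lesssim t^\alpha$. Du and Zhang \cite{DZ} proved that $\beta_d(\alpha,S)\ge\frac{d-1}{d}\alpha$ for both surfaces. Du \cite{Du} proved equality for the paraboloid when $d\ge3$ and $d-1\le\alpha<d$.

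\begin{theorem}\label{fractal}
Let $d\ge5$ and $\frac d2<\alpha<d$. There is $c>0$ such that $C_{S^{d-1}}(X)^2\lesssim R^{\frac\alpha d-c}$ whenever $|X\cap B_t|\lesssim t^\alpha$ for all balls with $t\ge1$. Consequently $\beta_d(\alpha,S^{d-1})>\frac{d-1}{d}\alpha$, and
$$\beta_d(\alpha,S^{d-1})>\beta_d(\alpha,P^{d-1})\qquad\text{for all } d-1\le\alpha<d .$$
\end{theorem}

\subsection{Summary of our approach}
A set that nearly attains \eqref{ciw} must do so at every smaller scale. At the smallest scales this produces an extremal configuration for the multilinear Kakeya inequality with many directions through each point. A projection theorem rules this out unless $X$ is zero-dimensional there.

We then move up through the scales. The first scale $\lambda$ at which the extension operator could become large is one where $X$ has the same ball growth as $\lambda^{1/2}\Z^{d-1}\times\{0\}$. For the paraboloid this really happens, because the phase of the $TT^*$ kernel is bilinear on two horizontal hyperplanes. For the sphere the phase is $|x-y|$. We difference it once in each variable and treat the increments as new variables. The resulting phase on $\R^{2d}\times\R^{2d}$ is nondegenerate, and H\"ormander's $L^2$ estimate gives cancellation. So there is no such first scale.

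\subsection{Related work}
Spherical averages were introduced into the distance set problem by Mattila \cite{Ma}, and Wolff \cite{Wo} found their decay rate in the plane. A solution of Falconer's conjecture has now been announced \cite{OA}, but it does not determine $\beta_d(\alpha,S^{d-1})$. To our knowledge, the bound of \cite{DZ} was the best available in the range of Theorem \ref{fractal}. See \cite{P3} for recent sharp results on the paraboloid in $\R^3$, and \cite{Mu} for a distinction between the two surfaces in the additive energy of lattice points. Cairo and Zhang \cite{CZ} constructed $C^2$ hypersurfaces that attain the power loss which \eqref{ciw} allows in the Mizohata--Takeuchi problem.

Several of our steps have well-known models. The separation of broad and narrow parts comes from \cite{BG}, and the use of lower dimensional decoupling on the narrow part from \cite{DZ}. Kim \cite{Kim} recovers the Du--Zhang estimate from weighted decoupling, in a spirit close to \S\ref{fracsec}. Differencing a phase in order to exploit its nonlinearity on a fractal set is familiar from \cite{BDy}.

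\section*{Notations}

We write $e(t)=e^{2\pi it}$, $q=\frac{d+1}2$ and $\omega=\frac2d-\frac1q>0$. From now on the surface is the sphere.

We argue by contradiction, starting from a sequence of counterexamples with $R\to\infty$. Limits are taken along a fixed non-principal ultrafilter. We write $A\lea B$ if $A\le R^{o(1)}B$, and $A\lll B$ if $A\le R^{-c}B$ for some $c>0$ that may depend on the sequence. Thus either $A\lll B$ or $A\gea B$. An estimate that holds for every sequence of auxiliary choices holds uniformly, since we may make the worst choice for each $R$.

By the uncertainty principle we may take $X$ to be a union of lattice unit cubes, with volume $|X|$. Let $M(X,t)$ be the best constant in
$$\int_X|F|^2\le M(X,t)\,t^{-1}\|F\|_2^2,$$
where $\hat F$ is supported within $O(1/t)$ of the sphere. Then $C_{S^{d-1}}(X)^2\lesssim M(X,R)$. We put $\rho(X,T)=|X\cap T|/|T|$.

We call $X$ \emph{uniform}, with branching function $h$, if for $0\le a\le1$ every dyadic cube of side $\sim R^a$ that meets $X$ contains a part of $X$ of volume $R^{h(a)+o(1)}$. Here $0\le h'\le d$. By pigeonholing, every $X$ has a uniform subset of volume $\gea|X|$.

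Fix nested partitions of the sphere into $\delta$-caps, for dyadic $\delta$. For a $\delta$-cap $\sigma$, let $\sigma^*$ be the tube of radius $\delta^{-1}$ and length $\delta^{-2}$ centered at $0$ in the direction of $\sigma$. A \emph{$\delta$-slab} is the union of the $\delta$-caps that meet $\{|\theta\cdot w|\le\delta\}$, where $w$ is a unit vector.

An \emph{$r$-packet} $F_T$ is a standard wave packet on a translate $T$ of $\theta^*$, where $\theta=\theta(T)$ is an $r^{-1}$-cap. We write $m_T=\|F_T\|_2^2$. Packets are almost orthogonal and satisfy $|F_T|^2\lesssim m_T/|T|$. If $F=\sum F_T$ and $\sigma$ is a larger cap, then $F_\sigma=\sum_{\theta(T)\subset\sigma}F_T$. As usual we suppress rapidly decaying tails. Accordingly, tubes and cubes are enlarged by a power of $\log R$ when they are intersected with other sets, and this power may decrease from one step to the next.

\section{Proof of Theorems \ref{main} and \ref{growth}}

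We use two known estimates. The first is the wave packet form of \eqref{ciw}. It is a consequence of refined decoupling \cite{GIOW}, see \cite{CIW}. In every dimension, for any family of $r$-packets and any weight $w\ge0$ of polynomial size,
\begin{equation}\label{W}
\int\Big|\sum_TF_T\Big|^2w\lea\sum_Tm_T\Big(\frac1{|T|}\int_Tw^q\Big)^{1/q}.
\end{equation}
Given a set $X_\sigma$ for each $\delta$-cap, where $\delta\ge r^{-1}$, we can apply \eqref{W} to each $F_\sigma$. This gives
\begin{equation}\label{W2}
\sum_\sigma\int|F_\sigma(x)|^2\rho(X_\sigma,x+\sigma^*)^{1/q}\,\dd x\lea\sum_\sigma\sum_{\theta(T)\subset\sigma}m_T\,\rho(X_\sigma,T)^{1/q}.
\end{equation}

The second is the estimate of Du and Zhang \cite[Corollary 1.7]{DZ}. If $1\le\alpha\le d$ and $|X\cap B_u|\le Ku^\alpha$ for $1\le u\le t$, then
\begin{equation}\label{DZ}
M(X,t)\lea K^{2/d}\,t^{\alpha/d}.
\end{equation}
It is written there for the paraboloid. Its proof applies to positively curved surfaces (see \cite[Theorem 2.3]{DZ}), uniformly over the parabolic rescalings of the sphere. For $\alpha<1$, $K\lea1$ and $d\ge3$, the bound \eqref{DZ} is immediate from $TT^*$.

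Theorem \ref{main} follows from the next proposition, applied with $\rho_0=n(X)R^{-q}$. When $n(X)\lea1$ it follows from \eqref{W}.

\begin{proposition}\label{prop}
Let $d\ge4$ and $\kappa>0$. Suppose that $X\subset B_{R^{O(1)}}$ and $|X\cap B_t|\lea t^{d-\kappa}$ for $1\le t\le R^{1/2}$. Let $F=\sum F_T$ be a sum of $R^{1/2}$-packets with $\rho(X,T)\lea\rho_0$, where $\rho_0\ggg R^{-q}$. Then
$$\int_X|F|^2\lll\rho_0^{1/q}\sum_Tm_T .$$
\end{proposition}

The proof relies on two lemmas, which are proved in \S\ref{oscsec} and \S\ref{incsec}. The first is the only place where we distinguish the sphere from the paraboloid.

\begin{lemma}\label{osc}
For $d\ge4$ there is $\eta>0$ with the following property. Let $0<\ell\le1$ and $\lambda=R^{\ell+o(1)}$. Let $X$ be uniform, with
$$h(s)\le(d-1)(s-\ell/2)_++\eta\ell\qquad(0\le s\le\ell).$$
Let $\chi$ be supported in $|z|\sim\lambda$, with $|\partial^j\chi|\lesssim_j\lambda^{-\frac{d-1}2-|j|}$. Then the operator with kernel $\chi(x-y)e(\pm|x-y|)$ has norm $\lea1$ on $L^2(X)$.
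\end{lemma}

\begin{lemma}\label{inc}
Let $0<\gamma<d$ and $\tau>0$, and let $\lea$ refer to a parameter $r\to\infty$. Let $x$ be a random point of $\Z^d\cap B_{O(r)}$. Let $T$ be a random line, taking $r^{O(1)}$ values, with direction $\theta$ and $\operatorname{dist}(x,T)\lea1$. The following cannot all hold.
\begin{enumerate}
\item[(i)] The support of $x$ has $\lea t^\gamma$ points in every ball $B_t$, $t\ge1$.
\item[(ii)] $\bP(|\theta\cdot w|\le\delta\mid x)\lea\delta^\tau$ for all unit vectors $w$ and all $\delta\ge r^{-1/2}$.
\item[(iii)] With probability tending to $1$, $\bP(x\mid T)\lea r^{-\gamma/d}$.
\end{enumerate}
\end{lemma}

\subsection{Two preliminary estimates}

\begin{lemma}\label{step}
For $d\ge4$ there is $\eta'>0$ such that, if $X$ is uniform, $0<a\le\frac12$ and
\begin{equation}\label{Pa}
h(s)\le(d-1)(s-a)_+\qquad(0\le s\le2a),
\end{equation}
then $M(X,R^{\ell})\lea1$ for all $\ell\le\min(1,2a(1+\eta'))$.
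\end{lemma}

\begin{proof}
By $TT^*$ and stationary phase, $M(X,t)$ is bounded by $O(1)$ plus a sum of operator norms as in Lemma \ref{osc}, over dyadic $\lambda\lesssim t$. For $\lambda=R^{s+o(1)}$, Schur's test bounds the norm by $R^{h(s)-(d-1)s/2+o(1)}$. This is $\lea1$ if $s\le2a$. If $2a\le s\le2a(1+\eta')$ with $\eta'=\eta/(2d)$, then Lemma \ref{osc} applies, because $h'\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Pigeonhole the size of $\int|F|^2$ over the unit cubes of $X$, and pass to a uniform subset. Then \eqref{Pa} holds with $a=\beta$. Now use Lemma \ref{step} and the trivial inequality $M(X,R)\lesssim(R/t)M(X,t)$.
\end{proof}

\begin{lemma}\label{narrow}
Let $F$ be a sum of $r$-packets and $r^{-1/2}\le\delta\le1$. For each $r$-cube $Q$, let $S_Q$ be a union of $\delta$-caps inside one $\delta$-slab, and let $F_Q=\sum_{\sigma\subset S_Q}F_\sigma$. Let $X_\sigma$ be the union of the sets $X\cap Q$ with $\sigma\subset S_Q$, and put $\rho_\sigma(x)=\rho(X_\sigma,x+\sigma^*)$. Then
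$$\sum_Q\int_{X\cap Q}|F_Q|^2\lea\sum_\sigma\int|F_\sigma|^2\rho_\sigma^{2/d}.$$
\end{lemma}

\begin{proof}
Fix $Q$, and rotate so that the slab is normal to $e_d$. Then $|F_Q|$ is locally constant at scale $\delta^{-1}$ in the direction $e_d$. So we may replace $1_{X\cap Q}$ by the weight $w\lea1$ given by the density of $X\cap Q$ in boxes of size $1\times\dots\times1\times\delta^{-1}$.

On a slice $x_d=\text{const}$, each $F_\sigma$ has spectrum within $O(\delta^2)$ of an $O(\delta)$-cap of $S^{d-2}$, and these caps have bounded overlap. Decompose the $F_\sigma$ into $\delta^{-1}$-packets in $\R^{d-1}$, with tubes $U$. For dyadic $\rho$ and $v$, let $G_\rho$ be the sum of the packets on whose tubes $w$ has average $\sim\rho$. Let $Y_v$ be the union of the unit cubes of the slice on which $w\sim v$. This set has density $\lea\rho/v$ in those tubes. So \eqref{W} in dimension $d-1$ gives
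\begin{equation}\label{slice}
v\int_{Y_v}|G_\rho|^2\lea v^{1-2/d}\rho^{2/d}\sum_{U\text{ in }G_\rho}m_U .
\end{equation}
We have $\rho\lea\rho_\sigma(x)$ for $x\in U$, when $U$ comes from $F_\sigma$. Sum over $v$ and $\rho$, integrate in $x_d$, and sum over $Q$. The last sum is harmless because $\delta^{-2}\le r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Suppose that the conclusion fails. After pigeonholing and normalizing $F$, we may assume that $X$ is uniform, that $\int|F|^2\sim1$ on each unit cube of $X$, and that
\begin{equation}\label{top}
\rho_0^{1/q}\sum_Tm_T\lea|X|.
\end{equation}

\smallskip\noindent\textbf{Step 1: smaller scales.}
Let $0<a\le\frac12$ and $r\sim R^a$. For each $r^{-1}$-cap $\sigma$, decompose $F_\sigma$ into $r$-packets, with tubes $U$. Discard those that miss $X$, and sort the others by the dyadic size of $\rho(X,U)$. For some $\rho\gea r^{-(d+1)}$, the sum $G$ of the packets with $\rho(X,U)\sim\rho$ satisfies
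\begin{equation}\label{G1}
\textstyle\int|G|^2\gea1\ \text{ on each unit cube of a set } X'\subset X \text{ with } |X'|\gea|X| .
\end{equation}
Let $m$ be the sum of the masses $m_U$ of the packets in $G$. By \eqref{W2} and \eqref{top},
\begin{equation}\label{G2}
\rho^{1/q}m\lea\sum_\sigma\int|F_\sigma|^2\rho(X,x+\sigma^*)^{1/q}\,\dd x\lea|X| .
\end{equation}

\smallskip\noindent\textbf{Step 2: $X$ is zero-dimensional at small scales.}
Let $\gamma=\limsup_{a\to0}h(a)/a$, so that $\gamma\le d-\kappa$. We claim that $\gamma=0$. Suppose not, and choose $a_j\to0$ with $h(a_j)/a_j\to\gamma$. For each $j$ choose a term of our sequence for which all the factors $R^{o(1)}$ above are at most $r^{1/j}$, where $r\sim R^{a_j}$. For the rest of this step we work with the new sequence, and $\lea$ refers to $r$.

We now have $|X\cap B_t|\lea t^\gamma$ for $1\le t\le r^2$. Also $|X\cap Q|\gea r^\gamma$ for each $r$-cube $Q$ that meets $X$. By \eqref{G1} and \eqref{G2},
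\begin{equation}\label{tight}
\int_X|G|^2\gea\rho^{1/q}m .
\end{equation}
We keep \eqref{tight} after restricting $X$ and the packets to a suitable $r^2$-cube, and discarding the packets with $m_U\le r^{-C}m$.

Put $\tau=\omega(d-\gamma)/2$, and let $\Lambda=r^{o(1)}$ be a parameter. For each $r$-cube $Q$ that meets $X$, consider the packets through $Q$. Suppose that some $\delta$-slab with $\delta\ge r^{-1/2}$ carries more than a fraction $\Lambda\delta^\tau$ of their remaining mass. Remove the packets with directions in this slab, and repeat. At most $O(\Lambda^{-1}\delta^{-\tau}\log r)$ slabs of width $\delta$ are removed. Assign each removed direction to a widest removed slab that contains it. The part assigned to a $\delta$-slab is then a union of $\delta$-caps.

Apply Lemma \ref{narrow}, with $S_Q$ equal to the part assigned to the $i$-th removed $\delta$-slab at $Q$. Since $\rho_\sigma\lea\delta^{d-\gamma}$, we have $\rho_\sigma^{2/d}\lea\delta^{2\tau}\rho_\sigma^{1/q}$. By \eqref{W2}, the corresponding function has $L^2(X)$ norm $\lea\delta^\tau(\rho^{1/q}m)^{1/2}$. Summing over $i$ and $\delta$, everything removed has norm $\lea\Lambda^{-1}(\rho^{1/q}m)^{1/2}$. The implied factor does not depend on $\Lambda$. So we can choose $\Lambda=r^{o(1)}$ such that \eqref{tight} holds for what remains.

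Write $U\sim Q$ if the packet on $U$ passes through $Q$ and remains there. Let $n_U$ be the number of $Q$ with $U\sim Q$. Then $n_U\lea n:=\rho r^{d+1-\gamma}$. Apply \eqref{DZ} at scale $r$ on each $Q$, together with local orthogonality. We get
$$n^{\frac2{d+1}}r^{\frac{2\gamma}{d+1}-2}m=\rho^{1/q}m\lea r^{\frac\gamma d-1}\sum_Qr^{-1}\sum_{U\sim Q}m_U=r^{\frac\gamma d-2}\,\bar n\,m,$$
where $\bar n=m^{-1}\sum m_Un_U$. Since $\bar n\lea n$, it follows that $\bar n\gea r^{\gamma/d}$.

Choose a random pair $U\sim Q$ with probability proportional to $m_U$, and rescale by $r^{-1}$. The cubes satisfy (i) of Lemma \ref{inc}, by our two bounds on $X$. The removal procedure gives (ii). Given $U$, the cube $Q$ is uniform among $n_U$ choices, and $\bP(n_U\le\bar n/\log r)\le1/\log r$. This gives (iii). We have contradicted Lemma \ref{inc}, so $\gamma=0$.

\smallskip\noindent\textbf{Step 3: moving up through the scales.}
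We return to the original sequence. We claim that if $r\sim R^a$ and $M(X,r^2)\lea1$, then \eqref{Pa} holds.

Indeed, \eqref{G1} gives $|X|\lea r^{-2}m$. Comparing with \eqref{G2}, we find that $\rho=r^{-(d+1)}R^{o(1)}$ and $m\lea r^2|X|$. So each tube $U$ meets $\lea1$ cubes of $X$, and
$$\sum_{\text{cubes of }X}\ \sum_{U\text{ through the cube}}\frac{m_U}{|U|}\lea r^{1-d}|X| .$$
By \eqref{G1} and Cauchy--Schwarz, most cubes of $X'$ therefore lie in $\gea r^{d-1}$ tubes. There are $O(r^{d-1})$ directions, so the tubes in one direction cover $\gea|X|$ cubes of $X$. For $s\le2a$, a cube of side $R^s$ meets $\lea R^{(d-1)(s-a)_+}$ of these parallel tubes. As $X$ is uniform, \eqref{Pa} follows.

By Step 2, $h(s)\le\frac{d-1}2s$ for small $s$. So Schur's test, as in Lemma \ref{step}, gives $M(X,R^{2a})\lea1$ for some $a>0$. The claim and Lemma \ref{step} allow us to replace $a$ by $\min(\frac12,(1+\eta')a)$. After finitely many steps we have $M(X,R)\lea1$. Then \eqref{top} gives
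$$|X|\lea R^{-1}\sum_Tm_T\lea R^{-1}\rho_0^{-1/q}|X|\lll|X|,$$
a contradiction. \qed

\section{Proof of Lemma \ref{osc}}\label{oscsec}

Suppose that there is no such $\eta$. A diagonal argument gives a sequence, whose large parameter is now $\lambda$, in which $X$ is uniform,
$$|X\cap B_t|\lea(1+t\lambda^{-1/2})^{d-1}\qquad(1\le t\lesssim\lambda),$$
and the operator has norm at least $1$.

There are two dyadic cubes, of side a small multiple of $\lambda$ and at distance $\sim\lambda$, between which the norm is $\gtrsim1$. By Schur's test, $X$ has volume $\gea\lambda^{(d-1)/2}$ in each. Let $\mu$ and $\nu$ be the normalized Lebesgue measures on these two parts of $X$, rescaled by $\lambda^{-1}$. For both measures, a dyadic cube of side $\lambda^{-s}$ has mass $0$ or $\lambda^{-f(s)+o(1)}$, where
\begin{equation}\label{f}
f(0)=0,\qquad0\le f'\le d,\qquad f(s)\ge(d-1)s\quad(0\le s\le\tfrac12).
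\end{equation}

The rescaled operator $L^2(\nu)\to L^2(\mu)$ has kernel $\lea1$ and norm $\gea1$. So its top singular functions are $\lea1$ pointwise. Expanding the amplitude in a Fourier series, we find $|u|,|v|\le1$ with
\begin{equation}\label{nocanc}
\Big|\iint u(x)v(y)e(\lambda|x-y|)\,\dd\mu(x)\,\dd\nu(y)\Big|\gea1 .
\end{equation}

\subsection{The choice of a scale}
Put
$$\Gamma(b)=f(1-2b)+f(\tfrac12)-f(b)-d(1-2b).$$
We claim that there is $b\in(\frac14,\frac12)$ with $f'(b)>1$ and $\Gamma(b)>0$.

By \eqref{f}, $\Gamma(b)\ge\phi(b):=f(\frac12)-f(b)-(1-2b)$. Moreover $\phi(\frac14)\ge\frac{d-4}4$ and $\phi(\frac12)=0$. If $\phi(\frac14)>0$, there is $b$ with $\phi(b)>0$ and $\phi'(b)<0$. Then $f'(b)>2$, as required.

Otherwise $d=4$, $f(\frac12)=\frac32$, and $f(s)=4s$ on $[0,\frac14]$. Since $f(\frac12)-f(\frac5{16})\ge\frac14>\frac3{16}$, there is $b\in(\frac5{16},\frac12)$ with $f'(b)>1$. If $b\ge\frac38$, then $\Gamma(b)=f(\frac12)-f(b)>0$. If $b<\frac38$, we use $f(b)-f(1-2b)\le4(3b-1)_+$ to get $\Gamma(b)\ge\min(8b-\frac52,\frac32-4b)>0$. This proves the claim.

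\subsection{Differencing}
Let $\epsilon\sim\lambda^{-b}$ be dyadic and $N=\lambda\epsilon^2$. Choose $x$ according to $\mu$, and choose $x+\epsilon k$ according to $\mu$ conditioned on the $\epsilon$-cube containing $x$. Let $\tilde\mu$ be the law of $(x,k)$. Define the law $\tilde\nu$ of $(y,l)$ in the same way. Split \eqref{nocanc} into pairs of $\epsilon$-cubes and apply Cauchy--Schwarz twice. This gives
\begin{equation}\label{box}
\Big|\iint e(N\Psi_\epsilon)\,\dd\tilde\mu\,\dd\tilde\nu\Big|\gea1,
\end{equation}
where, with $z=x-y$,
$$\Psi_\epsilon=\epsilon^{-2}\big(|z+\epsilon k|+|z-\epsilon l|-|z|-|z+\epsilon k-\epsilon l|\big).$$
In every $C^j$ norm we have $\Psi_\epsilon=\Psi+O(\epsilon)$, where
$$\Psi=\frac{k\cdot l}{|z|}-\frac{(k\cdot z)(l\cdot z)}{|z|^3}.$$

A ball of radius $N^{-1}$ in $\R^{2d}$ confines $x$ to a ball of radius $\sim\lambda^{-(1-2b)}$. Given $x$, it confines $x+\epsilon k$ to a ball of radius $\lambda^{-1/2}$. So its mass under $\tilde\mu$ or $\tilde\nu$ is
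\begin{equation}\label{mass}
\lea\lambda^{-f(1-2b)-f(1/2)+f(b)}\sim N^{-d}\lambda^{-\Gamma(b)} .
\end{equation}

We compute the mixed Hessian of $\Psi$ in the variables $(x,k)$ and $(y,l)$. By rotation and scaling it suffices to work at $z=e_d$. Write $k=(k',k_d)$, $l=(l',l_d)$ and $s=k'\cdot l'$. At $z=e_d+w$, up to $O(|w|^3)$,
\begin{align*}
\Psi={}&s\big(1-w_d+w_d^2-\tfrac12|w'|^2\big)-(k'\cdot w')(l'\cdot w')\\
&-(1-2w_d)(k_dl'+l_dk')\cdot w'+k_dl_d|w'|^2 .
\end{align*}
The $(k',l')$ block of the Hessian is the identity. Eliminate it, and then use the row of $k_d$ and the column of $l_d$ to simplify the rest. Up to signs of rows and columns, this leaves
$$\begin{pmatrix}(k_dl_d-s)I-l'k'^{T}&k_dl'&k'\\ l_dk'^T&s&0\\ l'^T&0&0\end{pmatrix},$$
whose determinant is $\pm(s-k_dl_d)^{d-3}\big(2s^3-(k\cdot l)|k'|^2|l'|^2\big)$. For general $z$, put $D=z\cdot z$ and $p=(k\cdot z)(l\cdot z)$. Then the determinant is, up to sign, a power of $|z|$ times the polynomial
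\begin{multline*}
P=(D\,k\cdot l-2p)^{d-3}\Big[2(D\,k\cdot l-p)^3\\
-D(k\cdot l)\big(D|k|^2-(k\cdot z)^2\big)\big(D|l|^2-(l\cdot z)^2\big)\Big].
\end{multline*}
The only property of $P$ that we need is
\begin{equation}\label{null}
P=(-2)^{d-2}p^{d}\quad\text{on the complex cone }D=0 .
\end{equation}

\begin{lemma}\label{nondeg}
For each fixed $\zeta>0$, $(\tilde\mu\times\tilde\nu)\{|P|\le\lambda^{-\zeta}\}\lll1$.
\end{lemma}

Assume this for the moment, and take $\zeta$ small. We may insert in \eqref{box} a smooth cutoff to the region $|P|\gtrsim\lambda^{-\zeta}$. Split this region into cubes of side $\lambda^{-C\zeta}$. By H\"ormander's theorem \cite{Ho}, the resulting oscillatory integral operator has norm $\lesssim\lambda^{O(\zeta)}N^{-d}$ on $L^2(\R^{2d})$. Its kernel has frequencies $O(N)$, so we may smooth both measures at scale $N^{-1}$. By \eqref{mass}, the smoothed measures have squared $L^2$ norm $\lea N^{d}\lambda^{-\Gamma(b)}$. The integral is therefore $\lea\lambda^{O(\zeta)-\Gamma(b)}\lll1$. This contradicts \eqref{box} and proves Lemma \ref{osc}.

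\subsection{Proof of Lemma \ref{nondeg}}
Let $\K$ be the ring of real sequences $t$ with $|t|\lea1$, modulo those with $|t|\lll1$. This is a field, and $-1$ is not a sum of squares in it. Call a sequence of sets \emph{large} if its measure is $\gea1$. For a sequence of uniformly bounded sets $\cA$, let $\overline\cA$ be the Zariski closure of the classes over $\K$ of all sequences of points of $\cA$. A polynomial over $\K$ vanishes on $\overline\cA$ exactly when a lift of it is $\lll1$ uniformly on $\cA$. We need two observations.

(a) \emph{Suppose that a probability measure gives balls of radius $\delta=\lambda^{-s}$ mass $\lea\delta^{\sigma}$ for all small $s>0$. Then $\dim\overline\cA\ge\sigma$ for every large $\cA$.} Let $j=\dim\overline\cA$. After a rational change of coordinates, each coordinate beyond the first $j$ satisfies on $\overline\cA$ a monic equation whose coefficients are polynomials in the first $j$. Lift these equations and take the real parts of their roots. We find that $\cA$ lies within $\lambda^{-c}$ of a semialgebraic set of dimension $j$ and bounded complexity. Such a set is covered, in a bounded region, by $O(\delta^{-j})$ balls of radius $\delta$ \cite{YC}. Hence $j\ge\sigma$.

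(b) \emph{Every large set has a large subset $\cA$ all of whose large subsets have the same closure, and this closure is irreducible.} Choose $\cA$ with $\overline\cA$ minimal. If $|g_1g_2|\le\lambda^{-c}$ on $\cA$, then one factor is at most $\lambda^{-c/2}$ on a large subset, and so vanishes on $\overline\cA$. Since its $\K$-points are dense, $\overline\cA$ is also irreducible over the algebraic closure of $\K$.

Now suppose that $E=\{|P|\le\lambda^{-\zeta}\}$ is large. The points $(y,l)$ with a large section of $E$ contain a large set $\cB$ as in (b), whose sections are uniformly large. Then a large set of $(x,k)$ have a large section of $E$ inside $\cB$. For each of these, $P(x,k;\cdot)$ vanishes on $\overline\cB$. Among them choose $\cA$ as in (b). Thus $P=0$ on $V\times W$, where $V=\overline\cA$ and $W=\overline\cB$.

Let $V_0$ and $W_0$ be the closures of the projections of $V$ and $W$ to the variables $x$ and $y$. By (a) and \eqref{f}, they have dimension at least $d-1$. Since $f'(b)>1$, the law of $k$ given $x$ satisfies the hypothesis of (a) with some $\sigma>1$. There is a large subset of $\cA$ whose nonempty fibres over $x$ are all large, and this subset is dense in $V$. So the generic fibre $V_x$ has dimension at least $2$. The same is true of $W_y$.

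We work over the algebraic closure of $\K$ from now on. The function $D=|x-y|^2$ is a nondegenerate pairing of the vectors $(1,x,|x|^2)$ and $(1,y,|y|^2)$. On $V_0$ and on $W_0$ these vectors span at least $d+1$ of the $d+2$ dimensions, so $D$ has rank at least $d$ on $V_0\times W_0$. An invertible function on a product of irreducible varieties has rank one \cite{Ro}. Hence $D=0$ defines a nonempty divisor in $V_0\times W_0$. Let $Z$ be one of its components. Then $Z$ dominates both factors. Otherwise $V_0$ or $W_0$ would lie in two distinct null cones, and would have dimension at most $d-2$.

By \eqref{null}, for generic $(x,y)\in Z$ one of $V_x$, $W_y$ is orthogonal to $x-y$. By symmetry we may assume that it is $V_x$. Fix a generic $x$. The subspace $V_x^\perp$ has dimension at most $d-2$, and it contains a family of null vectors $x-y$ of dimension at least $d-2$. So it is totally isotropic of dimension $d-2$. This forces $d=4$ and $V_x\subset V_x^\perp$. Hence $k\cdot k=0$ on $V$. As the $\K$-points are dense in $V$, we get $k=0$ on $V$, a contradiction. \qed

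\section{Proof of Lemma \ref{inc}}\label{incsec}

We use He's extension \cite[Theorem 1]{He} of Bourgain's projection theorem \cite{Bo}, in the following case. Here $|A|_\delta$ is the $\delta$-covering number and $\pi_\theta$ is the projection along $\theta$.

\begin{theorem}[He]\label{he}
Given $0<\sigma<d$ and $\tau>0$, there is $\e>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit ball of $\R^d$, and let $\nu$ be a probability measure on directions. Assume that $|A|_\delta\ge\delta^{-\sigma+\e}$. Assume also that for all $t\ge\delta$, all balls $B_t$ and all unit vectors $w$,
$$|A\cap B_t|_\delta\le\delta^{-\e}t^\tau|A|_\delta,\qquad\nu\{|\theta\cdot w|\le t\}\le\delta^{-\e}t^\tau .$$
Then for $\theta$ outside a set of $\nu$-measure at most $\delta^\e$, every $A'\subset A$ with $|A'|_\delta\ge\delta^\e|A|_\delta$ satisfies $|\pi_\theta A'|_\delta\ge\delta^{-\frac{d-1}d\sigma-\e}$.
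\end{theorem}

Suppose that (i)--(iii) hold. Let $x_s$ be the dyadic cube of side $\sim r^s$ containing $x$, and let $\theta^u$ be the cap of size $\sim r^{-u}$ containing $\theta$. Let $p_{s,u}$ be the cube of side $\sim r^s$ containing the projection of $x$ along the center of $\theta^u$.

We first regularize. For each tuple $Z$ formed from these variables and $T$, we may assume that $-\log_r\bP(Z)$ converges in probability to a constant $H(Z)$. To arrange this, pigeonhole the dyadic size of $\bP(Z)$ for a slowly growing list of tuples with rational parameters, and condition on the resulting event of probability $r^{-o(1)}$. Conditioning changes the probability of most values of any variable by a factor $r^{o(1)}$. So (i)--(iii) survive, after discarding a few values of $x$. Other parameters follow by continuity. The number $H(Z)$ is also the limit of the normalized Shannon entropy, and obeys the same rules. We call a value \emph{typical} if its probability has the size given by $H$.

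Put
$$h(s)=H(x\mid x_s),\qquad g(s)=H(x\mid x_s,T).$$
These functions are Lipschitz, with $0\le h'\le d$ and $0\le g'\le\min(h',1)$ almost everywhere. By (i) and (iii),
\begin{equation}\label{gh}
h(s)\le\gamma s,\qquad g(1)\ge\gamma/d .
\end{equation}

\textbf{Claim.} For almost every $s$ with $0<h'(s)<d$, we have $g'(s)<h'(s)/d$.

\begin{proof}[Proof of Claim]
Consider the mutual information
\begin{align*}
I(s,u)&=H(x_s\mid x_{s+u})-H(x_s\mid x_{s+u},\theta^u)\\
&=H(\theta^u\mid x_{s+u})-H(\theta^u\mid x_s).
\end{align*}
The second expression telescopes, so $\int_0^{1-u}I(s,u)\,\dd s\le uH(\theta^u)\le du^2$. Hence for almost every $s$ we have $I(s,u)=o(u)$ as $u\to0$ through powers of $2$. Fix such an $s$, at which $g$ and $h$ are differentiable and $\sigma=h'(s)\in(0,d)$. Let $\e$ be given by Theorem \ref{he} for $\sigma$ and $\min(\sigma,\tau)$. Fix a sufficiently small $u$, and put $\delta=r^{-u}$.

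Condition on a typical cube $x_{s+u}$, and rescale it to unit size. Let $A$ consist of the typical cubes $x_s$ in it whose ancestors, at a fine finite grid of intermediate scales, are also typical. Since $h'(s)=\sigma$, the set $A$ satisfies the hypotheses of Theorem \ref{he}. So does the conditional law of $\theta^u$, by (ii).

For most values of $\theta^u$, let $A'\subset A$ consist of the cubes for which $x_s$ and $p_{s,u}$ are also typical given $\theta^u$. Since $I(s,u)=o(u)$, we have $|A'|\ge\delta^\e|A|$. Theorem \ref{he} now gives
$$H(p_{s,u}\mid x_{s+u},\theta^u)\ge\big(\tfrac{d-1}d\sigma+\e\big)u .$$
The pair $(x_{s+u},T)$ determines $\theta^u$ and $p_{s,u}$ up to $r^{o(1)}$ choices. Likewise $(x_s,\theta^u)$ determines $p_{s,u}$ up to $O(1)$ choices. Therefore
\begin{align*}
g(s+u)-g(s)&=H(x_s\mid x_{s+u},T)\le H(x_s\mid x_{s+u},\theta^u,p_{s,u})\\
&\le h(s+u)-h(s)-\big(\tfrac{d-1}d\sigma+\e\big)u .
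\end{align*}
Letting $u\to0$, we get $g'(s)\le\sigma/d-\e$.
\end{proof}

Where $h'$ equals $0$ or $d$, the inequality $g'\le h'/d$ is trivial. Comparing with \eqref{gh}, we conclude that $g=h/d$, that $h(1)=\gamma$, and that $h'\in\{0,d\}$ almost everywhere.

Since $\gamma<d$, there is $s_0<1$ with $h'(s_0)=0$. Also $h(s_0)<h(1)$ by \eqref{gh}. If $h$ is constant on an interval to the right of $s_0$, move $s_0$ close to the right end of the maximal such interval. In either case there is $s_1\in(s_0,s_0+\frac12)$ with
$$h'(s_1)=d,\qquad h(s_1)-h(s_0)<\tau(s_1-s_0).$$
Choose $s_2>s_1$ so close to $s_1$ that $h(s_2)-h(s_0)<\tau(s_1-s_0)$.

Let $x'$ be a conditionally independent copy of $x$ given $(x_{s_2},T)$. Since $g(s_2)>g(s_1)$, we have $|x-x'|\ge r^{s_1}$ with probability tending to $1$. On this event, $\pm\theta$ is within $\lea r^{s_0-s_1}$ of the direction from $x$ to the cube $x'_{s_0}$. With probability tending to $1$, this cube is one of the $r^{h(s_2)-h(s_0)+o(1)}$ typical cubes in $x_{s_2}$. By (ii), the probability that both events occur is at most
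$$r^{h(s_2)-h(s_0)-\tau(s_1-s_0)+o(1)}\to0 .$$
This contradiction proves the lemma. \qed

\section{Fractal weights}\label{fracsec}

We now prove Theorem \ref{fractal}. The bound $C_{S^{d-1}}(X)^2\lesssim R^{s}$ for $\alpha$-dimensional sets implies $\beta_d(\alpha,S^{d-1})\ge\alpha-s$, by a standard duality (see \cite{Wo,DZ}). So it suffices to prove the first assertion.

Put $\kappa=d-\alpha<\frac d2$ and $r\sim R^{1/2}$. If the assertion fails, there are sets $X\subset B_R$ with $|X\cap B_t|\lea t^{d-\kappa}$, and sums $F$ of $r$-packets of total mass $m$, such that
\begin{equation}\label{fail}
\int_X|F|^2\gea R^{-\kappa/d}m .
\end{equation}
We may assume that all $m_T\ge R^{-O(1)}m$. We may also assume that $X$ has density $\sim\rho_0$ in each $r$-cube that it meets. If $\cQ$ is the set of these cubes, then
\begin{equation}\label{Qcount}
\rho_0\lea r^{-\kappa},\qquad|\cQ|\lea r^{d-2\kappa}\rho_0^{-1}.
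\end{equation}

\subsection{Sorting the directions}
Take dyadic numbers $1=\delta_0>\dots>\delta_J\sim r^{-1/2}$ with $J\sim\sqrt{\log R}$ and $\delta_j/\delta_{j+1}=R^{o(1)}$. Fix $Q\in\cQ$, and weight the directions by the masses of the packets through $Q$.

Start with the whole sphere as a piece of level $0$. Given a piece of level $j<J$, repeatedly remove its intersection with a $\delta_{j+1}$-slab that carries more than half of its remaining mass. Each removed part becomes a piece of level $j+1$, and what is left is \emph{final}. Pieces of level $J$ are also final. This produces at most $(C\log R)^J=R^{o(1)}$ final pieces.

A final piece of level $j<J$ is a union of $\delta_{j+1}$-caps inside a $\delta_j$-slab. So it splits into $R^{o(1)}$ unions of such caps, each inside a $\delta_{j+1}$-slab. Moreover, $d$ independent random directions from the piece have determinant $\gtrsim\delta_{j+1}^{d-1}$ with probability $\gtrsim1$.

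By pigeonholing, there are one level $j$ and sets $S_Q$ as in Lemma \ref{narrow}, each inside a final piece of that level, such that
\begin{equation}\label{pig}
\int_X|F|^2\lea\sum_Q\int_{X\cap Q}|F_Q|^2 .
\end{equation}
Here $\delta=\delta_{j+1}$ if $j<J$, and $\delta=\delta_J$ if $j=J$. In the notation of that lemma, put
$$\bar\rho=m^{-1}\sum_\sigma\sum_{\theta(T)\subset\sigma}m_T\,\rho(X_\sigma,T).$$
We always have $\bar\rho\lea\rho_0\lea R^{-\kappa/2}$.

If $j<J$ we can do better. The multilinear Kakeya inequality with determinants \cite{BG,CV} states that
$$\sum_Q\Big(\sum_{T_1,\dots,T_d\text{ through }Q}m_{T_1}\cdots m_{T_d}|\theta(T_1)\wedge\dots\wedge\theta(T_d)|\Big)^{\frac1{d-1}}\lea m^{\frac d{d-1}} .$$
Let $m(Q)$ be the mass of the final piece containing $S_Q$. By H\"older's inequality, $\sum_Qm(Q)\lea|\cQ|^{1/d}\delta^{-(d-1)/d}m$. Since $\bar\rho\,m\lea\rho_0r^{-1}\sum_Qm(Q)$, we obtain from \eqref{Qcount}
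\begin{equation}\label{kak}
\bar\rho^{1/q}\lea R^{-\kappa/d}\,\delta^{-(d-1)\omega}\qquad(j<J).
\end{equation}

\subsection{The case $\delta\gea1$}
There are $R^{o(1)}$ caps $\sigma$. So the right side of \eqref{pig} is $\lea\int_{X_\sigma}|F_\sigma|^2$ for one of them. We may further keep only the packets with $\rho(X_\sigma,T)\sim\rho$, for one value of $\rho$. Their mass $m'$ satisfies $m'\le m$ and $\rho m'\lesssim\bar\rho m$, so $\rho^{1/q}m'\lesssim\bar\rho^{1/q}m$.

If $\rho\ggg R^{-q}$, then Proposition \ref{prop} and \eqref{kak} show that the integral is $\lll R^{-\kappa/d}m$. Otherwise \eqref{W} shows that it is $\lea R^{-1}m$. Both contradict \eqref{fail}.

\subsection{The case $\delta\lll1$}
Fix $0<\e<\min(1,d-2\kappa)$. We improve Lemma \ref{narrow} by applying Proposition \ref{prop} in dimension $d-1\ge4$, at scale $\delta^{-2}$.

Consider a term \eqref{slice} with $\rho\ge\delta^{d-\e}$. If $v\lll1$, the factor $v^{1-2/d}$ is a power gain. If $v\gea1$, then $Y_v$ has density $\lea t^{-\kappa}$ in the balls of radius $t\le\delta^{-1}$ in the slice. The tubes $U$ have volume $\delta^{-d}$, so Proposition \ref{prop} applies and again gives a power gain. For the terms with $\rho<\delta^{d-\e}$ we use $\rho^{2/d}\le\delta^{(d-\e)\omega}\rho^{1/q}$. Thus for some $c>0$,
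\begin{equation}\label{two}
\int_X|F|^2\lea R^{-c}\sum_\sigma\int|F_\sigma|^2\rho_\sigma^{2/d}+\delta^{(d-\e)\omega}\sum_\sigma\int|F_\sigma|^2\rho_\sigma^{1/q}.
\end{equation}

For the first term, fix $\sigma$ and a level set $Y=\{\rho_\sigma\sim\rho\}$. Rescale so that $\sigma^*$ becomes a unit cube. Then $F_\sigma$ has spectrum within $O(1/(R\delta^2))$ of a rescaled sphere. A ball of radius $u$ corresponds to a tube of radius $u/\delta$, in which $X$ has density $\lea(u/\delta)^{-\kappa}$. So the rescaled $Y$ satisfies the hypothesis of \eqref{DZ} with $K\lea\rho^{-1}\delta^\kappa$. We get
$$\rho^{2/d}\int_Y|F_\sigma|^2\lea\delta^{2\kappa/d}(R\delta^2)^{-\kappa/d}\|F_\sigma\|_2^2=R^{-\kappa/d}\|F_\sigma\|_2^2 .$$
Hence the first term of \eqref{two} is $\lll R^{-\kappa/d}m$.

By \eqref{W2} and H\"older's inequality, the second term is $\lea\delta^{(d-\e)\omega}\bar\rho^{1/q}m$. If $j<J$, then \eqref{kak} bounds this by $\delta^{(1-\e)\omega}R^{-\kappa/d}m$. If $j=J$, then $\delta\sim R^{-1/4}$ and $\bar\rho\lea R^{-\kappa/2}$, and we get the bound
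$$R^{-\frac{(d-\e)\omega}4-\frac\kappa{d+1}}m=R^{-\frac\omega4(d-\e-2\kappa)}R^{-\kappa/d}m .$$
In both cases this is $\lll R^{-\kappa/d}m$. We have contradicted \eqref{fail}, and Theorem \ref{fractal} is proved. \qed

\section{Further directions}

Apart from Lemma \ref{osc}, the proof of Theorem \ref{main} works for $d=3$. In that dimension our argument for the lemma just fails, since $f(s)=2s$ gives $\Gamma\equiv0$.

\begin{ques}
Does Lemma \ref{osc} hold for $d=3$?
\end{ques}

A positive answer would give Theorems \ref{main} and \ref{growth} for $d=3$, and Theorem \ref{fractal} for $d=4$. In the plane the lemma is false as stated, because of arithmetic progressions on a line, so such sets would need separate treatment. The questions of \cite{IZ} about $R^{1/2}$-separated planar sets are not settled here.

Finally, once the spherical and parabolic decay rates are known to differ, one would like to know the size of the gap.

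\begin{ques}
What is $\beta_d(\alpha,S^{d-1})$ for $d-1\le\alpha<d$? In particular, is $\beta_d(\alpha,S^{d-1})-\frac{d-1}d\alpha$ bounded below by a constant multiple of $d-\alpha$ as $\alpha\to d$?
\end{ques}

\end{document}
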